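\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}
\advance\hoffset-20mm \advance\textwidth40mm

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EA}{EA}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\supp}{supp}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}

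\begin{document}

\title[A congruence subgroup theorem for tame automorphisms]{A congruence subgroup theorem for groups of tame polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group generated by the elementary automorphisms of degree at most two of the affine $n$-space over a commutative ring. For $n\ge 18$ we find all finite simple quotients of $G$: these are the alternating groups which $G$ induces on the closed points of given degree over a finite residue field. For $n\ge 25$ we show that a normal subgroup of finite reduced level has finite index and contains a congruence subgroup up to a central error. In particular, over the integers the smallest nontrivial quotient of $G$ is the alternating group of degree $2^n$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, $R$ is a commutative ring with unit and $\A^n_R=\Spec R[x_1,\ldots,x_n]$. A polynomial $f$ which does not involve $x_i$ defines the \emph{elementary automorphism}
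\[e_i(f)\colon (x_1,\ldots,x_n)\mapsto (x_1,\ldots,x_i+f,\ldots,x_n).\]
These automorphisms generate the group $\EA_n(R)$. We study its subgroup
\[G_n(R)=\langle e_i(f)\mid \deg f\le 2\rangle .\]
It contains $\EA_{n-1}(R)$, see Lemma~\ref{lem:gates}, and it is finitely generated if $R$ is $\Z$ or a finite field. For a finite commutative $R$-algebra $\Lambda$, the kernel of the action of $G_n(R)$ on $\Lambda^n$ is called a \emph{congruence subgroup}.

Let $\fm\subset R$ be a maximal ideal with $R/\fm=\F_q$. Then $G_n(R)$ permutes the set $X(\fm,m)$ of closed points of degree $m$ of $\A^n_{\F_q}$, that is, the set of Galois orbits of size $m$ in $\overline{\F}_q^{\,n}$. Our first theorem says that these actions account for every finite simple quotient.

\begin{theorem}\label{thm:simple}
Let $n\ge 18$ and $G=G_n(R)$.
\begin{itemize}
\item[(i)] For any maximal ideal $\fm$ of finite index and any $m\ge1$, the group induced by $G$ on $X(\fm,m)$ is $\Alt(X(\fm,m))$. The kernels of these actions are pairwise distinct.
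\item[(ii)] If $N\lhd G$ and $G/N$ is a finite simple group, then $N$ is one of these kernels.
\end{itemize}
\end{theorem}

By the \emph{level} of a normal subgroup $N$ of $G_n(R)$ we mean
\[\lev(N)=\{f\in R[x_3,\ldots,x_n]\mid e_1(f)\in N\}.\]
This is an ideal, and it has finite index whenever $N$ does. At square-free levels we control all quotients, and not only the simple ones.

\begin{theorem}\label{thm:reduced}
Let $n\ge 25$, and let $N$ be a normal subgroup of $G=G_n(R)$ such that the ring $R[x_3,\ldots,x_n]/\lev(N)$ is finite and reduced. Then $N$ has finite index in $G$, and $[G,\Gamma]\subset N$ for some congruence subgroup $\Gamma$.
\end{theorem}

Here are two explicit consequences; $\mu$ stands for the M\"obius function.

\begin{corollary}\label{cor:main}
\begin{itemize}
\item[(a)] For $n\ge 18$ the finite simple quotients of $G_n(\Z)$ are exactly the alternating groups of degrees
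\[\frac1m\sum_{d\mid m}\mu(m/d)\,p^{nd},\qquad p\ \text{prime},\quad m\ge1 .\]
The least index of a proper subgroup of $G_n(\Z)$ equals $2^n$.
\item[(b)] For $n\ge 25$ the normal closure in $G_n(\F_q)$ of the single automorphism $e_1(x_3^q-x_3)$ has index at most two in the kernel of the action on $\F_q^{\,n}$.
\end{itemize}
\end{corollary}

The congruence subgroup problem for a group of automorphisms asks to what extent its finite quotients come from the finite quotients of the object acted upon. For $\SL_n(\Z)$, $n\ge3$, all of them do \cite{Men,BMS}. For linear groups over polynomial rings there is a central error governed by $K_2$; see \cite{KN}.

In the nonlinear case, what is known concerns the construction of quotients. Bass and Lubotzky \cite{BL} used congruence subgroups to prove that finitely generated groups of polynomial automorphisms are residually finite. The permutations induced by tame automorphisms over finite fields were studied in \cite{Mau,MW,MR}. The result closest to Theorem~\ref{thm:simple}(i) is due to Maubach and Rauf.

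\begin{theorem}[{\cite[Thm.~5.1]{MR}}]
For $n\ge3$, the group induced by the tame automorphisms of $\A^n_{\F_q}$ on the closed points of degree $m$ contains the alternating group.
\end{theorem}

Caprace and Kassabov \cite{CK} used the same actions to find groups of tame automorphisms with Kazhdan's property (T) and infinitely many alternating quotients; see also \cite{BK}. These results do not say whether there are other simple quotients. To our knowledge, this converse question had not been answered for any group of this kind, and it is the subject of Theorems~\ref{thm:simple}(ii) and~\ref{thm:reduced}. For comparison, the alternating quotients of a finitely presented group cannot be found by an algorithm \cite{BELS}.

Over a field of characteristic zero, $G_n$ and the affine group generate the whole tame group for $n\ge3$, by a theorem of Derksen \cite[Sect.~5.2]{vdE}. Over a finite field the tame group is not finitely generated \cite{BS}, and $G_n$ is a natural finitely generated substitute for it. Our arguments need a spare variable in each elementary automorphism, so they do not cover $\EA_n(R)$ itself. Nor do they determine the full congruence kernel, that is, the kernel of the map from the profinite completion onto the congruence completion. The bounds $18$ and $25$ have not been optimized.

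\smallskip
\noindent{\bf Question 1.} \emph{Is the congruence kernel of $G_n(\Z)$ prosolvable for large $n$?}

\smallskip
\noindent{\bf Question 2.} \emph{Does $\EA_n(\F_q)$, for large $n$, have a non-abelian finite simple quotient which is not alternating?}
\smallskip

The proofs rest on the distinction between two kinds of pairs of elementary automorphisms. We say that $e_i(f)$ and $e_j(h)$ form a \emph{$2$-cycle} if $f$ involves $x_j$ and $h$ involves $x_i$. A pair which is not a $2$-cycle is triangular and obeys a commutator formula. For a $2$-cycle there is no such formula: in characteristic zero, two root subgroups forming a $2$-cycle generate a group containing a non-abelian free group \cite[Sect.~3]{AZ}. To a set $Z$ of at most three closed points we attach the subgroup $C(Z)$ generated by the elementary automorphisms which are trivial near $Z$. We show that, for any given generator $u$ of $G$, this subgroup has a generating set with no $2$-cycle against $u$. Hence the groups $C(Z)$ are permuted by conjugation exactly as the sets $Z$ are. On the other hand, a suitable $C(Z)$ centralizes a lift of a $3$-cycle, and Theorem~\ref{thm:simple} follows. Rewriting an automorphism as a commutator by means of a spare variable is a classical device, see e.g.\ \cite{Smi}. The general plan is modelled on proofs of the centrality of $K_2$, cf.\ \cite{vdK}. A relative of Corollary~\ref{cor:main}(b) for $q=2$ is the complete set of rewriting rules for reversible circuits with auxiliary bits in \cite{IKY}. The classification of finite simple groups is not used.

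Section~\ref{sec:prelim} collects the commutator formulas, some facts on finite fields, and the reduction to a standard level. In Section~\ref{sec:pair} we prove that two elementary automorphisms separated by an idempotent commute at that level. Theorem~\ref{thm:simple} is proved in Section~\ref{sec:simple}, and Theorem~\ref{thm:reduced} and Corollary~\ref{cor:main} in Section~\ref{sec:reduced}.

\section{Preliminaries on elementary automorphisms}\label{sec:prelim}

From now on $n\ge18$, $G=G_n(R)$ and $A=R[x_1,\ldots,x_n]$. For $J\subset\{1,\ldots,n\}$ we put $A_J=R[x_j\mid j\in J]$ and $\A^J=\Spec A_J$. Automorphisms are composed as maps of $\A^n_R$, and we write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. A monomial may have any coefficient in $R$.

\subsection{Gates}
Borrowing a word from reversible computing, we call $e_i(f)$ a \emph{gate} if $f\in A_J$ for some $J$ with $i\notin J$ and $|J|\le n-2$. The index $i$ is its \emph{direction}. Besides $e_i(f)e_i(f')=e_i(f+f')$, one has
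\begin{align}
e_i(f)^u&=e_i(f\circ u) &&\text{if $u=e_j(h)$, $j\ne i$, and $h$ does not involve $x_i$},\label{eq:conj}\\
[e_i(fx_j),e_j(h)]&=e_i(fh) &&\text{if $j\ne i$ and $f,h$ involve neither $x_i$ nor $x_j$}.\label{eq:comm}
\end{align}

\begin{lemma}\label{lem:gates}
\begin{itemize}
\item[(a)] $G$ contains all gates and all even permutations of the coordinates.
\item[(b)] $G$ is perfect and is the normal closure of $e_1(1)$.
\item[(c)] The level of a normal subgroup $N$ of $G$ is an ideal.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $i,s\notin J$ be distinct. For $f\in A_J$ and $j\in J$ we have $e_i(x_jf)=[e_i(x_jx_s),e_s(f)]$, and likewise with $i$ and $s$ interchanged. Induction on the degree of a monomial gives the first assertion. The second holds since $\SL_n(\Z)$ is generated by elementary matrices.

(b) Let $f$ be a monomial of degree at most two which involves neither $x_i$ nor $x_s$. Then $e_i(f)=[e_i(fx_s),e_s(1)]$. Moreover, $e_s(1)=[e_s(x_1),e_1(1)]$ for $s\ne1$.

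(c) If $f\in\lev(N)$ and $h$ is an element of $R$ or one of $x_3,\ldots,x_n$, then $N$ contains $e_2(f)=[e_2(x_1),e_1(f)]$, and so $e_1(hf)=[e_1(hx_2),e_2(f)]$.
\end{proof}

\subsection{Closed points over finite fields}

\begin{lemma}\label{lem:points}
Let $\kappa=\F_q$.
\begin{itemize}
\item[(a)] For $\alpha,\beta\in\bar\kappa$ there is $P\in\kappa[x]$ with $\kappa(\alpha+P(\beta))=\kappa(\alpha,\beta)$.
\item[(b)] If $|J|\ge2$, the group generated by the $e_i(P(x_j))$, where $i\ne j$ lie in $J$, is transitive on the closed points of $\A^J_\kappa$ of any given degree.
\item[(c)] Two distinct closed points of $\A^J_\kappa$ have distinct projections to $\A^U_\kappa$ for some $U\subset J$ with $|U|\le2$.
\item[(d)] Any closed point of $\A^3_\kappa$ has at least four distinct translates by vectors of $\kappa^3$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $F=\kappa(\alpha,\beta)$, $L=\kappa(\beta)$ and $d=[L:\kappa]$. Let $F'\supset\kappa$ be the subfield of $F$ of prime index $\ell$, and suppose $\alpha+t\in F'$ for some $t\in L$. Then $LF'=F$, so $[L:L\cap F']=\ell$, and such elements $t$ form a coset of $L\cap F'$. Thus $\alpha+t$ fails to generate $F$ for at most $\sum_{\ell\mid d}q^{d/\ell}<q^d$ values of $t\in L$.

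(b) By (a) we can make the first coordinate of a point generate its field of definition $F$, and then make all other coordinates zero. Two generators $\gamma,\gamma'$ of $F$ are joined by the moves $(\gamma,0)\mapsto(\gamma,\gamma')\mapsto(\gamma',\gamma')\mapsto(\gamma',0)$.

(c) Let $\xi,\eta\in\bar\kappa^J$ represent two closed points whose projections agree for all such $U$. The sets $\{r\in\Z\mid \xi_j^{q^r}=\eta_j\}$, $j\in J$, are pairwise intersecting cosets of subgroups of $\Z$. By the Chinese remainder theorem they have a common element, so the two closed points coincide.

(d) If $c\in\kappa^3$ fixes the closed point represented by $\xi$, then $\xi+c=\sigma_c(\xi)$ for a unique automorphism $\sigma_c$ of $\kappa(\xi)$ over $\kappa$. The map $c\mapsto\sigma_c$ is an injective homomorphism. Hence the stabilizer is cyclic, of order at most $p=\operatorname{char}\kappa$, and the orbit has at least $q^3/p\ge4$ elements.
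\end{proof}

\subsection{Standard levels}\label{ss:level}
Fix a proper ideal $\fa\subset R$ of finite index and integers $M,e\ge1$. Put
\[\Omega=\bigcup_{\fm\supset\fa,\ m\mid M}X(\fm,m),\qquad I=\fa A+\fr^e,\qquad B=A/I,\]
where $\fr\subset A$ is the ideal of polynomials vanishing on $\Omega$. Then $B$ is a finite ring with $\Spec B=\Omega$, and it is reduced if $e=1$. Every polynomial self-map of $\A^n_R$ sends $\Omega$ into itself. Therefore $\fr$ and $I$ are stable under all endomorphisms of the $R$-algebra $A$. This applies in particular to the retraction $r_J\colon A\to A_J$ which kills the other variables.

Let $N_I$ be the normal closure in $G$ of the gates $e_i(f)$ with $f\in I$, and let
\[\bar G=G/N_I .\]
This group acts on $B$ and on $\Omega$.

\begin{lemma}\label{lem:level}
Let $N$ be a proper normal subgroup of $G$ whose level has finite index. Then $N\supset N_I$ for suitable $\fa,M,e$. If the level is a radical ideal, one can take $e=1$.
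\end{lemma}

\begin{proof}
Let $J=\{3,\ldots,n\}$. The ideal $\fa=\lev(N)\cap R$ is proper by Lemma~\ref{lem:gates}(b). Choose $M$ divisible by the degrees of all points of $\Spec(A_J/\lev(N))$. Then $\fr\cap A_J$ lies in the radical of $\lev(N)$, and we choose $e$ so that the $e$th power of this radical lies in $\lev(N)$. We get
\[I\cap A_J=r_J(I)\subset\fa A_J+(\fr\cap A_J)^e\subset\lev(N).\]
Any gate $e_i(f)$ with $f\in I$ is conjugate, by an even permutation, to a gate $e_1(f')$ with $f'\in I\cap A_J$.
\end{proof}

Let $B_J$ be the image of $A_J$ in $B$. For $Z\subset\Omega$ we denote by $Z_J$ its projection to $\A^J$. Then $\Spec B_J=\Omega_J$ consists of all closed points of $\A^J$ which lie over the ideals $\fm\supset\fa$ and have degree dividing $M$. A subset $Y\subset\Omega_J$ determines an idempotent $1_Y\in B_J$. As an element of $B$, it is the idempotent of the preimage of $Y$ in $\Omega$.

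For $f\in B_J$, where $i\notin J$ and $|J|\le n-2$, any lift of $f$ to $A_J$ defines the same element $e_i(f)\in\bar G$, again called a gate. It does not depend on $J$ either: if $F\in A_J$ and $F'\in A_{J'}$ are two lifts, then $r_{J'}(F)\in A_{J\cap J'}$ is a third one. Formulas \eqref{eq:conj} and \eqref{eq:comm} hold in $\bar G$ whenever all their terms are gates. Finally, multiplication by an idempotent $\eps\in B$ is a ring homomorphism $B\to\eps B$, so that for $F\in B$
\begin{equation}\label{eq:idem}
\eps\cdot(F\circ e_j(\eps h))=\eps\cdot(F\circ e_j(h)),\qquad (1-\eps)\cdot(F\circ e_j(\eps h))=(1-\eps)F .
\end{equation}

\section{Commutation for a pair of gates}\label{sec:pair}

We keep the notation of subsection~\ref{ss:level} and compute in $\bar G$. The next proposition applies to $2$-cycles as well.

\begin{proposition}\label{prop:sep}
Let $\eps\in B_U$ be an idempotent, where $|U|\le n-8$. Consider gates
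\[b=e_i(\eps f),\quad f\in B_J,\qquad c=e_j((1-\eps)f'),\quad f'\in B_{J'},\]
where $U\subset J\cap J'$, $i\notin J$, $j\notin J'$ and $|J|,|J'|\le n-2$. Then $b$ and $c$ commute.
\end{proposition}

\begin{example}
Let $R=\F_2$ and let $I$ be the ideal of $\F_2^n$, so that $x_3$ is an idempotent of $B$. The involutions $e_1(x_3x_2)$ and $e_2((1+x_3)x_1)$ generate an infinite dihedral subgroup of $G$, while their images in $\bar G$ commute.
\end{example}

We first break a gate into gates which involve few variables.

\begin{lemma}\label{lem:narrow}
Let $\eps\in B_U$ be an idempotent, where $U\subset J$, $|U|\le n-4$, $|J|\le n-2$, and let $i\notin J$. For $f\in B_J$ the gate $e_i(\eps f)$ is a product of gates $e_k(\eps h)$, where $k\notin U$ and $h$ is a monomial of degree at most two not involving $x_k$.
\end{lemma}

\begin{proof}
Choose $s\notin J\cup\{i\}$. For $j\in J$ and $f\in B_J$, formula \eqref{eq:comm} gives
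\[e_i(\eps x_jf)=[e_i(\eps x_jx_s),\,e_s(\eps f)],\]
and likewise with $i$ and $s$ interchanged. We conclude by induction on the degree of a monomial.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:sep}.}
Apply Lemma~\ref{lem:narrow} to $b$ and to $c$. We may then assume that $U$ and the directions and variables of both gates lie in a set $P$ with $|P|\le|U|+6\le n-2$, and that $i,j\notin U$. The case $i=j$ is clear, so let $i\ne j$. Choose $k\notin P$ and write
\[b=[v,v'],\qquad v=e_i(\eps x_k),\quad v'=e_k(\eps f).\]
The element $\eps x_k$ does not involve $x_j$, and $(1-\eps)f'$ does not involve $x_k$. By \eqref{eq:conj} and \eqref{eq:idem},
\[c^{\,v}=e_j\big((1-\eps)(f'\circ v)\big)=c,\qquad (v')^{c}=e_k\big(\eps\,(f\circ c)\big)=v'.\]
The middle terms are gates, since their variables lie in $(P\setminus\{j\})\cup\{k\}$ and in $P$, respectively. Thus $c$ commutes with $v$ and $v'$, and hence with $b$.\qed

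\section{Simple quotients}\label{sec:simple}

The aim of this section is the following statement about $\bar G$. We derive it, together with Theorem~\ref{thm:simple}, after the two subsections below.

\begin{proposition}\label{prop:simple}
The image of $\bar G$ in $\Sym(\Omega)$ is the direct product of the groups $\Alt(X(\fm,m))$, where $\fm\supset\fa$ and $m\mid M$. Any homomorphism of $\bar G$ onto a simple group factors through this image.
\end{proposition}

\subsection{Removing $2$-cycles}

\begin{definition}
For $Z\subset\Omega$ put $B_J(Z)=\{f\in B_J\mid 1_{Z_J}f=0\}$. We let $C(Z)$ be the subgroup of $\bar G$ generated by the gates $e_i(f)$ with $f\in B_J(Z)$, $i\notin J$, $|J|\le n-2$.
\end{definition}

Notice that $B_J(Z)\subset B_{J'}(Z)$ for $J\subset J'$.

\begin{lemma}\label{lem:eight}
If $|Z|\le3$, then $C(Z)$ is generated by the gates $e_j(f)$ with $f\in B_J(Z)$, $j\notin J$, $|J|\le8$.
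\end{lemma}

\begin{proof}
Any $f\in B_J(Z)$ is the sum of the elements $1_yf$, $y\in\Omega_J\setminus Z_J$. By Lemma~\ref{lem:points}(c), for each such $y$ there is $U\subset J$ with $|U|\le6$ such that the projection of $y$ does not belong to $Z_U$. (Points over different maximal ideals of $R$ have distinct projections for every $U$.) Then $1_yf$ is a multiple of $\eps=1-1_{Z_U}\in B_U(Z)$, and Lemma~\ref{lem:narrow} applies.
\end{proof}

The next lemma transfers the dependence on the variables $x_j$, $j\in J$, to gates whose directions we may choose.

\begin{lemma}\label{lem:move}
Let $|Z|\le3$, $|J|\le8$, $j\notin J$ and $f\in B_J(Z)$. Choose a set $W$ of three indices and one more index $l$, all outside $J\cup\{j\}$. Then $e_j(f)$ belongs to the subgroup generated by
\begin{itemize}
\item[(I)] the gates $e_k(h)$ with $k\in W\cup\{l\}$ and $h\in B_J(Z)$;
\item[(II)] the gates $e_j(1_\zeta x_l)$ with $\zeta\in\Omega_W\setminus Z_W$.
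\end{itemize}
\end{lemma}

\begin{proof}
Since $\sum_{\eta\in\Omega_W}1_\eta=1$, it suffices to treat $e_j(1_\eta f)$ for $\eta\in\Omega_W$. By Lemma~\ref{lem:points}(d) there is $c\in R^W$ such that $\zeta=\eta+c\notin Z_W$. Put
\[\eps=1-1_{Z_J},\qquad t=\prod_{w\in W}e_w(c_w\eps).\]
Thus $t$ is a product of gates of type (I), and $\eps f=f$. By \eqref{eq:idem} we have $\eps\,(1_\zeta\circ t)=\eps\,1_\eta$. Therefore
\[[e_j(1_\zeta x_l),\,e_l(f)]^{\,t}=e_j(1_\zeta f)^{\,t}=e_j(1_\eta f).\qedhere\]
\end{proof}

\begin{proposition}\label{prop:equiv}
If $|Z|\le3$, then $g\,C(Z)\,g^{-1}=C(gZ)$ for all $g\in\bar G$.
\end{proposition}

\begin{proof}
The gates $u=e_i(h_0)$, where $h_0$ is a monomial of degree at most two, form a symmetric generating set of $\bar G$. So it is enough to show that $C(Z)^u\subset C(u^{-1}Z)$ for all such $u$ and all $Z$ with $|Z|\le3$. Let $P$ consist of $i$ and the indices of the variables of $h_0$.

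Take a generator $e_j(f)$ as in Lemma~\ref{lem:eight}. Since $|J\cup\{j\}\cup P|\le12$, we can apply Lemma~\ref{lem:move} with $W\cup\{l\}$ disjoint from $P$. For a gate of type (I), formula \eqref{eq:conj} gives $e_k(h)^u=e_k(h\circ u)$. As $u$ acts on $\A^{J\cup P}$ and $h\in B_{J\cup P}(Z)$, we have $h\circ u\in B_{J\cup P}(u^{-1}Z)$.

Let now $v=e_j(1_\zeta x_l)$ be of type (II). We have $(u^{-1}Z)_W=Z_W$, whence $1_\zeta\in B_W(u^{-1}Z)$ and $v\in C(u^{-1}Z)$. If $j=i$, then $v^u=v$. Otherwise $u^v=e_i(h_0\circ v)$ by \eqref{eq:conj}, and so
\[v^u=v\cdot e_i(h_0-h_0\circ v).\]
The element $h_0-h_0\circ v$ is a multiple of $1_\zeta$ in at most six variables. Hence $v^u\in C(u^{-1}Z)$.
\end{proof}

\subsection{From commutators of gates to $3$-cycles}\label{ss:cycles}

Put $V=\{1,\ldots,5\}$. Fix a point $\beta\in\Omega_{\{1,2,5\}}$ over a maximal ideal $\fm$, and let $\alpha\in\Omega_{\{5\}}$ be its projection. Let $\delta_k\in B_{\{k\}}$ be the idempotent of the point $x_k=0$ over $\fm$. Define
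\[\sigma=\delta_3\delta_4 1_\alpha,\qquad \tau=1_\beta,\qquad \delta=\delta_6\cdots\delta_n,\]
\[g=e_1(\sigma),\quad h=e_3(\tau),\qquad g'=e_1(\sigma\delta),\quad h'=e_3(\tau\delta),\qquad a_\beta=[g',h'].\]
Both $g'$ and $h'$ are gates, the spare variables being $x_2$ and $x_4$.

Let $S,T\subset\Omega_V$ be the subsets with $1_S=\sigma$ and $1_T=\tau$. They have exactly one common point $z$, given by $(x_1,x_2,x_5)\in\beta$ and $x_3=x_4=0$. We put
\[Z_0=\{z,\,g^{-1}z,\,h^{-1}z\}\subset\Omega_V,\qquad Z_\beta=Z_0\times\{(0,\ldots,0)\}\subset\Omega .\]

\begin{lemma}\label{lem:central}
The element $a_\beta$ centralizes $C(Z_\beta)$.
\end{lemma}

\begin{proof}
We start with two claims.

\medskip
\noindent{\bf Claim 1.} \emph{One has $a_\beta=\big((h')^{g}\big)^{-1}h'=(g')^{-1}(g')^{h}$.}

\medskip
\noindent\emph{Proof of Claim 1.} The element $1-\delta$ is a sum of multiples of the idempotents $1-\delta_k$, $k\ge6$, in $B_{\{6,\ldots,n\}}$. By Proposition~\ref{prop:sep} with $U=\{k\}$, the gates $e_1(\sigma(1-\delta))$ and $e_3(\tau(1-\delta))$ commute with both $g'$ and $h'$. Hence $[g,h']=[g',h']=[g',h]$.\qed

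\medskip
\noindent{\bf Claim 2.} \emph{Let $|J|\le8$, $f\in B_J(Z_\beta)$ and $k\notin J\cup V$. Then $e_k(f)$ commutes with $a_\beta$.}

\medskip
\noindent\emph{Proof of Claim 2.} Put $Y_1=T\cup g^{-1}T$ and $Y_2=S\cup h^{-1}S$. Since $g$ fixes every point outside $S$, we have $Y_1\subset T\cup\{g^{-1}z\}$. Similarly $Y_2\subset S\cup\{h^{-1}z\}$, and so $Y_1\cap Y_2\subset Z_0$.

Let $\delta'=\prod_{j\in J\setminus V}\delta_j$. As $f\in B_{J\cup V}(Z_\beta)$, we have $1_{Z_0}\delta'f=0$. Write $f=f_0+f_1+f_2$ in $B_{J\cup V}$, where
\[f_0=(1-\delta')f,\qquad f_1=(1-1_{Y_1})\delta'f,\qquad f_2=1_{Y_1}\delta'f .\]
Then $1_{Y_1}f_1=0$ and $1_{Y_2}f_2=0$.

By Proposition~\ref{prop:sep} with $\eps=\delta'$, the gate $e_k(f_0)$ commutes with $g'$ and $h'$. Next, $\tau$ annihilates both $f_1$ and $f_1\circ g^{-1}$. By Proposition~\ref{prop:sep} with $\eps=\tau$, the gate $h'$ commutes with $e_k(f_1)$ and with $g\,e_k(f_1)\,g^{-1}=e_k(f_1\circ g^{-1})$. Thus $e_k(f_1)$ commutes with $h'$ and $(h')^g$. In the same way, taking $\eps=\sigma$, we find that $e_k(f_2)$ commutes with $g'$ and $(g')^h$. By Claim~1, all three gates commute with $a_\beta$.\qed

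\medskip
Now take a generator $e_j(f)$ of $C(Z_\beta)$ as in Lemma~\ref{lem:eight}. Since $|J\cup\{j\}\cup V|\le14$ and $n\ge18$, we can apply Lemma~\ref{lem:move} with $W\cup\{l\}$ disjoint from $V$. The gates of type (I) commute with $a_\beta$ by Claim~2. For a gate of type (II), the point $\zeta$ is not the origin over $\fm$, so $1_\zeta$ is annihilated by $\eps=\prod_{w\in W}\delta_w$. Such a gate commutes with $g'$ and $h'$ by Proposition~\ref{prop:sep}.
\end{proof}

\begin{lemma}\label{lem:generate}
The elements $a_\beta$, $\beta\in\Omega_{\{1,2,5\}}$, normally generate $\bar G$. Each of them acts on $\Omega$ either trivially or as a $3$-cycle.
\end{lemma}

\begin{proof}
The points of $\Omega$ moved by $g'$ and by $h'$ lie in $S\times\{0\}$ and in $T\times\{0\}$, respectively. These two sets meet in one point, which gives the second assertion.

Let $\pi$ be a homomorphism from $\bar G$ which kills every $a_\beta$. Fix $\alpha\in\Omega_{\{5\}}$. The product of the gates $h'$ over all $\beta$ lying over $\alpha$ is $e_3(1_\alpha\delta)$, so its image commutes with $\pi(g')$. By \eqref{eq:conj} and \eqref{eq:idem} this means that
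\[\pi(e_1(\sigma\delta))=\pi(e_1(\sigma'\delta)),\]
where $\sigma'\in B_{\{3,4,5\}}$ is the idempotent of the point $(-1,0,\alpha)$. Take the commutator of $\pi(e_2(\sigma x_1))$ with both sides. Since $\sigma\sigma'=0$, formula \eqref{eq:comm} yields $\pi(e_2(\sigma\delta))=1$. Hence $\pi$ kills $e_1(\sigma\delta)=[e_1(x_2),e_2(\sigma\delta)]$.

Here $\sigma\delta$ is the idempotent of the point $(0,0,\alpha,0,\ldots,0)$ of $\Omega_{\{3,\ldots,n\}}$, and $\alpha$ is arbitrary. By Lemma~\ref{lem:points}(b) and \eqref{eq:conj}, $\pi$ kills $e_1(1_y)$ for every $y\in\Omega_{\{3,\ldots,n\}}$. The product of these gates is $e_1(1)$, so $\pi$ is trivial by Lemma~\ref{lem:gates}(b).
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:simple}.}
By Lemma~\ref{lem:generate}, the image of $\bar G$ in $\Sym(\Omega)$ is generated by $3$-cycles. Such a permutation group is the direct product of the alternating groups of its orbits. By Lemma~\ref{lem:points}(b), the orbits are the sets $X(\fm,m)$.

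Let $K$ be the kernel of the action on $\Omega$, and let $\pi\colon\bar G\to Q$ be a surjection onto a simple group. Since $\bar G$ is perfect, $Q$ has trivial center. Suppose that $\pi(K)\ne1$, so that $\pi(K)=Q$. By Lemma~\ref{lem:generate} there is $\beta$ with $\pi(a_\beta)\ne1$. By Proposition~\ref{prop:equiv}, $K$ normalizes $C(Z_\beta)$. Thus $\pi(C(Z_\beta))$ is a normal subgroup of $Q$. It centralizes $\pi(a_\beta)$ by Lemma~\ref{lem:central}, and therefore it is trivial.

Let $Z'$ be the image of $Z_\beta$ under the translation $e_6(1)$. The group $C(Z')$ is conjugate to $C(Z_\beta)$, so $\pi(C(Z'))=1$. But $x_6=1$ on $Z'$, while $\delta$ is a multiple of $\delta_6$. Hence $g',h'\in C(Z')$ and $\pi(a_\beta)=1$, a contradiction.\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:simple}.}
We have
\begin{equation}\label{eq:size}
|X(\fm,m)|\ge2^n .
\end{equation}
This is clear for $m=1$. For $m\ge2$, fix $\alpha$ of degree $m$ over $\F_q=R/\fm$; the $q^{m(n-1)}$ points of $\{\alpha\}\times\F_{q^m}^{\,n-1}$ are pairwise non-conjugate. So the alternating groups in question are non-abelian and simple.

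Any two of the sets $X(\fm,m)$ lie in a common $\Omega$, and (i) follows from Proposition~\ref{prop:simple}. In (ii), the level of $N$ has finite index, so $G/N$ is a quotient of some $\bar G$ by Lemma~\ref{lem:level}. By Proposition~\ref{prop:simple} it is a quotient of a finite direct product of non-abelian simple groups. A maximal normal subgroup of such a product is the kernel of the projection to a factor.\qed

\section{Reduced levels}\label{sec:reduced}

In this section $n\ge25$ and $e=1$, so that $B$ is a product of finite fields. Theorem~\ref{thm:reduced} is a consequence of the next proposition, whose proof occupies subsections~\ref{ss:trans} and~\ref{ss:stab}.

\begin{proposition}\label{prop:reduced}
The kernel of the action of $\bar G$ on the ring $B$ is central in $\bar G$.
\end{proposition}

\subsection{Transitivity on generating tuples}\label{ss:trans}
Fix $\beta$ as in subsection~\ref{ss:cycles}, and let $\Lambda=1_{Z_\beta}B$. This is a product of at most three finite extensions of $\kappa=R/\fm$. The group $\bar G$ acts on the set $Y\subset\Lambda^n$ of tuples which generate the $R$-algebra $\Lambda$. For $y\in Y$ we let $\supp y$ be the set of indices of its nonzero coordinates. For a set $P$ of at most $n-1$ indices, let $G_P\subset\bar G$ be generated by the gates whose direction and variables lie in $P$.

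\begin{lemma}\label{lem:reduce}
If $|P|=4$ and $y\in Y$, there is $\rho\in G_P$ such that $P\not\subset\supp(\rho y)$.
\end{lemma}

\begin{proof}
Let $P=\{1,2,3,4\}$. The first four coordinates of $y$ give at most three points $\xi_1,\xi_2,\ldots\in\bar\kappa^4$, one for each factor of $\Lambda$. We move them one at a time into the hyperplane $x_4=0$.

Suppose that the points $\xi_t$, $t<s$, lie in this hyperplane and $\xi_s$ does not. Choose $\theta\in\kappa[x_4]$ with $\theta(0)=0$ and $\theta(\xi_s)=1$. For $i\le3$ the gate $e_i(\theta f)$ fixes the earlier points and acts on $\xi_s$ as $e_i(f)$ does. By Lemma~\ref{lem:points}(a) we can therefore make the first coordinate of $\xi_s$ generate $\kappa(\xi_s)$. Then we can give $(x_2,x_3)(\xi_s)$ any value in $\kappa^2$, and we choose one which is not taken at the earlier points. Pick $\eta\in\kappa[x_2,x_3]$ equal to $1$ at $\xi_s$ and to $0$ at the earlier points, and $F\in\kappa[x_1]$ with $F(\xi_s)=x_4(\xi_s)$. The gate $e_4(-\eta F)$ completes the step.
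\end{proof}

Applying the lemma repeatedly, we see that $\Lambda$ is generated by three elements $\lambda_1,\lambda_2,\lambda_3$. Put $o=(\lambda_1,\lambda_2,\lambda_3,0,\ldots,0)\in Y$.

\begin{lemma}\label{lem:trans}
The group $\bar G$ is transitive on $Y$. If $P=\supp y\cup\{1,\ldots,6\}$ has at most $n-1$ elements, then $sy=o$ for some $s\in G_P$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reduce} we may assume $|\supp y|\le3$. Choose three indices in $\{1,\ldots,6\}\setminus\supp y$. Adding polynomials in the nonzero coordinates, we put $\lambda_1,\lambda_2,\lambda_3$ in these three places. Adding polynomials in these new coordinates, we make the old ones zero. It remains to apply an even permutation of $\{1,\ldots,6\}$.
\end{proof}

\subsection{The stabilizer of a generating tuple}\label{ss:stab}
Evaluation at $y\in Y$ is a surjection $B\to\Lambda$, which determines a set $Z_y\subset\Omega$ of at most three points. Since $B_J$ is reduced, an element $f\in B_J$ belongs to $B_J(Z_y)$ if and only if $f(y)=0$. Thus $C_y=C(Z_y)$ is the subgroup generated by the gates which fix $y$. By Proposition~\ref{prop:equiv},
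\begin{equation}\label{eq:equiv}
g\,C_y\,g^{-1}=C_{gy}\qquad\text{for all } g\in\bar G .
\end{equation}

\begin{lemma}\label{lem:stable}
Let $\supp y\subset P$, where $|P|\le n-4$. If $g\in G_P$ fixes $y$, then $g\in C_y$.
\end{lemma}

\begin{proof}
Choose a set $W$ of three indices outside $P$, and $t=\prod_{w\in W}e_w(F_w)$ with $F_w\in B_P$, such that the $W$-coordinates of $y'=ty$ are $\lambda_1,\lambda_2,\lambda_3$. Then $g$ fixes $y'$, and by \eqref{eq:conj}
\begin{equation}\label{eq:tg}
[t,g]=\prod_{w\in W}e_w(F_w\circ g-F_w)\in C_y .
\end{equation}

Write $g=b_m\cdots b_1$, where the $b_r$ are gates with direction and variables in $P$, and put $y_r=b_r\cdots b_1y'$. The $W$-coordinates of each $y_r$ generate $\Lambda$. So for $b_r=e_i(f)$ there is $f'\in B_W$ with $f'(y_{r-1})=f(y_{r-1})$. Put $b'_r=e_i(f')$. Since $|P|+2\le n-2$, the element $e_i(f-f')$ is a gate, and $b_r\in b'_r\,C_{y_{r-1}}$. By \eqref{eq:equiv} we obtain
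\[g\in b'_m\cdots b'_1\,C_{y'} .\]
The gates $b'_r$ commute, and their product has the form $\prod_{i\in P}e_i(f_i)$ with $f_i\in B_W$. This product fixes $y'$, so each of its factors does. Hence $g\in C_{y'}$, that is, $g^t\in C_y$. Since $g^t=g\,[t,g]^{-1}$, the lemma follows from \eqref{eq:tg}.
\end{proof}

\begin{lemma}\label{lem:stab}
For every $y\in Y$, the stabilizer of $y$ in $\bar G$ equals $C_y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trans} and \eqref{eq:equiv} we may take $y=o$. Let $go=o$. Write $g=u_m\cdots u_1$ with $u_r\in G_{P_r}$ and $|P_r|\le4$, and put $y_r=u_r\cdots u_1o$.

Suppose that $c=\max_r|\supp y_r|\ge12$, and let the maximum be attained at $r$; then $0<r<m$. Choose four indices in $\supp y_r$ outside $P_r\cup P_{r+1}$, and let $\rho$ be given by Lemma~\ref{lem:reduce} for these indices and for $y_r$. As $\rho$ commutes with $u_r$ and $u_{r+1}$, we can replace $u_{r+1}u_r$ by $\rho^{-1}u_{r+1}u_r\rho$. In the sequence of intermediate tuples, $y_r$ gets replaced by $\rho y_{r-1},\rho y_r,\rho y_{r+1}$. The tuples $y_{r-1},y_r,y_{r+1}$ agree in the four chosen places, so each new tuple has fewer than $c$ nonzero coordinates. After finitely many such steps we have $|\supp y_r|\le11$ for all $r$.

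Choose $s_r$ with $s_ry_r=o$ as in Lemma~\ref{lem:trans}, taking $s_0=s_m=1$. Then $g$ is the product of the elements $s_ru_rs_{r-1}^{-1}$. Each of them fixes $o$ and lies in $G_P$ for
\[P=\supp y_{r-1}\cup P_r\cup\{1,\ldots,6\},\qquad |P|\le21\le n-4 .\]
By Lemma~\ref{lem:stable} they all belong to $C_o$.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{prop:reduced}.}
Let $K$ be the kernel in question, and let $y\in Y$ be the image of $(x_1,\ldots,x_n)$, so that $Z_y=Z_\beta$. Since $K$ fixes $y$, Lemma~\ref{lem:stab} gives $K\subset C(Z_\beta)$. By Lemma~\ref{lem:central}, $K$ centralizes $a_\beta$, and this holds for every $\beta$. The centralizer of $K$ is a normal subgroup, so it equals $\bar G$ by Lemma~\ref{lem:generate}.\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:reduced}.}
We may assume $N\ne G$. By Lemma~\ref{lem:level}, $N\supset N_I$ with $e=1$. By Proposition~\ref{prop:reduced} the center of $\bar G$ has finite index, and so, by Schur's theorem, its commutator subgroup is finite. As $\bar G$ is perfect, it is finite. The kernel $\Gamma$ of the action of $G$ on $B^n$ fixes $(x_1,\ldots,x_n)$, hence acts trivially on the ring $B$. Therefore $[G,\Gamma]\subset N_I\subset N$.\qed

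\medskip
\noindent{\bf Proof of Corollary~\ref{cor:main}.}
(a) The displayed number is $|X(p\Z,m)|$, so the first assertion is Theorem~\ref{thm:simple}. A proper subgroup of index $d$ yields a nontrivial perfect quotient inside $\Alt(d)$. By \eqref{eq:size}, this quotient maps onto an alternating group of degree at least $2^n$. Hence $d\ge2^n$. Equality holds for the stabilizer of a point of $\F_2^{\,n}$.

(b) Take $\fa=0$ and $M=e=1$. The ideal $I\cap A_J$ is generated by the polynomials $x_j^q-x_j$, $j\in J$. By Lemma~\ref{lem:gates}(a) and (c), the normal closure of $e_1(x_3^q-x_3)$ is therefore $N_I$. Here $B$ is the ring of all functions $\F_q^{\,n}\to\F_q$. By Propositions~\ref{prop:simple} and~\ref{prop:reduced}, $\bar G$ is a perfect central extension of $\Alt(q^n)$. The Schur multiplier of the latter group has order two.\qed

\begin{thebibliography}{99}

\bibitem{AZ} I.~Arzhantsev and M.~Zaidenberg, \emph{Tits' type alternative for groups acting on toric affine varieties}, arXiv:2003.00037.

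\bibitem{BS} S.~Bara\'nczuk and T.~\'Slusarski, \emph{Iterated Cartier flux and non-finite generation of tame polynomial automorphism groups over finite fields}, arXiv:2608.24638.

\bibitem{BK} L.~Bartholdi and M.~Kassabov, \emph{Property (T) and many quotients}, arXiv:2308.14529.

\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Automorphisms of groups and of schemes of finite type}, Israel J. Math. 44 (1983), 1--22.

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\mathrm{SL}_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{BELS} M.~R.~Bridson, D.~M.~Evans, M.~W.~Liebeck and D.~Segal, \emph{Algorithms determining finite simple images of finitely presented groups}, arXiv:1710.07183.

\bibitem{CK} P.-E.~Caprace and M.~Kassabov, \emph{Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients}, arXiv:2210.00730.

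\bibitem{vdE} A.~van den Essen, \emph{Polynomial automorphisms and the Jacobian conjecture}, Progr. Math. 190, Birkh\"auser, Basel, 2000.

\bibitem{IKY} K.~Iwama, Y.~Kambayashi and S.~Yamashita, \emph{Transformation rules for designing CNOT-based quantum circuits}, Proc. 39th Design Automation Conference (2002), 419--424.

\bibitem{vdK} W.~van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. 39 (1977), 304--312.

\bibitem{KN} M.~Kassabov and N.~Nikolov, \emph{Universal lattices and property tau}, Invent. Math. 165 (2006), 209--224.

\bibitem{Mau} S.~Maubach, \emph{Polynomial automorphisms over finite fields}, Serdica Math. J. 27 (2001), 343--350.

\bibitem{MR} S.~Maubach and A.~Rauf, \emph{The profinite polynomial automorphism group}, arXiv:1410.8334.

\bibitem{MW} S.~Maubach and R.~Willems, \emph{Polynomial automorphisms over finite fields: mimicking non-tame and tame maps by the Derksen group}, arXiv:0912.3387.

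\bibitem{Men} J.~Mennicke, \emph{Finite factor groups of the unimodular group}, Ann. of Math. (2) 81 (1965), 31--37.

\bibitem{Smi} M.~K.~Smith, \emph{Stably tame automorphisms}, J. Pure Appl. Algebra 58 (1989), 209--212.

\end{thebibliography}

\end{document}
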